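# Lifting finite group actions from K-theory: the problems of Blackadar and Katsura

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blackadar asked whether every automorphism of order $n$ of the scaled dimension group of an AF algebra is induced by an automorphism of order $n$ of the algebra. We show that the answer is no in general, for every $n\ge2$, and yes for all simple AF algebras. More generally, every action of a finite group with cyclic Sylow subgroups on the Elliott invariant of a unital classifiable C\*-algebra lifts to the algebra. For an arbitrary finite group, traces add no obstruction to lifting. We also give an action of $(\mathbb Z/2)^3$ on the K-theory of a Kirchberg algebra that does not lift, which answers Katsura's lifting and splitting problems.

## 1. Introduction

Blackadar's problem [Bl, 10.11.3] is the following.

> Let $A$ be an AF algebra and $\sigma$ an automorphism of the scaled ordered group $K_0(A)$ with $\sigma^n=\mathrm{id}$. Is there $\alpha\in\mathrm{Aut}(A)$ with $\alpha_*=\sigma$ and $\alpha^n=\mathrm{id}$?

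Call a C\*-algebra *classifiable* if it is unital, simple, separable, nuclear, $\mathcal Z$-stable and satisfies the UCT. These algebras are classified by
$$KT(A)=(K_0(A),[1],K_1(A),T(A),\rho_A),$$
where $\rho_A:K_0(A)\to\mathrm{Aff}\,T(A)$ is the pairing. One can ask whether every finite group action on $KT(A)$ lifts to $A$; see [BS, Introduction]. For Kirchberg algebras and arbitrary groups this is Katsura's *lifting problem* [K]. His *splitting problem* asks whether $\mathrm{Aut}(A)\to\mathrm{Aut}(K_*(A))$ splits.

**Previous results.**

- For UCT Kirchberg algebras, Katsura [K, Theorem 3.5] proved that all actions of finite groups with cyclic Sylow subgroups on $(K_0,[1],K_1)$ lift. This extended work of Benson–Kumjian–Phillips [BKP] and Spielberg [Sp].
- Izumi [I2] determined the modules arising from Rokhlin actions on Kirchberg algebras. Girón Pacheco and Szabó [GS] extended this to $G$-kernels.
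- In the stably finite case, Barlak and Szabó [BS] lifted all actions of a finite group $G$ when $A$ is classifiable, tracially AF and absorbs $M_{|G|^\infty}$.
- Without UHF absorption, Zhang [Z1, Z2] lifted certain order two automorphisms of split form for simple AF and A$\mathbb T$ algebras.

The recent classification of strongly outer actions [X] concerns the complementary question of uniqueness. To our knowledge Blackadar's problem was open even for simple AF algebras and $n=2$, and no counterexample to any of these problems was known.

**New results.**

**Theorem A.** For every $n\ge2$ there are a unital AF algebra $A$ with finitely many ideals and an automorphism $\sigma$ of order $n$ of $(K_0(A),K_0(A)_+,[1])$ that is not induced by any $\alpha\in\mathrm{Aut}(A)$ with $\alpha^n=\mathrm{id}$.

**Theorem B.** Let $G$ be a finite group, $A$ a stably finite classifiable C\*-algebra, and $\sigma$ an action of $G$ on $KT(A)$. The following are equivalent.

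1. $\sigma$ is induced by an action on $A$.
2. The action on $(K_0(A),[1],K_1(A))$ is induced by an action on $A\otimes\mathcal O_\infty$.
3. This triple is equivariantly isomorphic to $(K_0(N),[1],K_1(N))$ for some unital separable nuclear UCT algebra $N$ with a $G$-action.

**Corollary C.** Let $G$ be a finite group with cyclic Sylow subgroups, for example $\mathbb Z/n$. Every action of $G$ on $KT(A)$, for $A$ classifiable, lifts to $A$. So does every action of $G$ on the scaled dimension group of a simple AF algebra, unital or not.

**Theorem D.** There is a $(\mathbb Z/2)^3$-module $M$, isomorphic to $\mathbb Z^6$ as a group, with the following property. No action of $(\mathbb Z/2)^3$ on a separable C\*-algebra with $K_1=0$ has $K_0\cong M$ or $K_0\cong\mathbb Q\oplus M$, where $\mathbb Q$ is the trivial module.

Thus Katsura's two problems have negative answers for the Kirchberg algebra with invariant $(\mathbb Z^6,0,0)$. The simple AF algebra with $K_0=\mathbb Q\oplus\mathbb Z^6$, strictly ordered by the first coordinate and with unit $(1,0)$, shows that Corollary C fails for general finite groups. We do not determine exactly which finite groups satisfy it.

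**Method.** Theorem B builds the symmetry on a model and recognises $A$ by classification, as Neagu [N], following Elliott–Sato–Thomsen [EST], does to construct flows with prescribed KMS states. We enlarge the K-theory of $A$ until the symmetry can be built on an auxiliary algebra. We then cancel the surplus in a six-term sequence. In [N] a surplus is similarly cancelled in the Pimsner–Voiculescu sequence. Here it is a rational vector space, cancelled in a Mayer–Vietoris sequence. Our inductive limits also use ideas of Goodearl [Go] and Jiang–Su [JS].

Theorems A and D rest on the fact that a $\mathbb Z/p$-action on an algebra lifts the Tate cohomology of its K-theory to characteristic zero. This was suggested by the rationality of Tate K-theory [GM] and its use by Treumann [Tr]. We prove what we need directly.

## 2. The obstruction

In Sections 2 and 3, $G=\langle\sigma\rangle$ has prime order $p$, and $\nu=1+\sigma+\dots+\sigma^{p-1}$. For a $G$-module $M$ put
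$$M_G=M/(1-\sigma)M,\qquad \hat H^0(M)=M^G/\nu M,\qquad \hat H^{-1}(M)=\ker(\nu:M_G\to M).$$
Both Tate groups vanish for free modules and for $\mathbb Z[1/p]$-modules. Also $\hat H^0(\mathbb Z)=\mathbb F_p$ and $\hat H^{-1}(\mathbb Z)=0$.

Call a separable C\*-algebra $A$ with a $G$-action *even* if $K_1(A)=0$, $K_0(A)$ is torsion-free, $\hat H^{-1}(K_0(A))=0$, and $\hat H^0(K_0(A))$ is finite. Let $\mathfrak o=\mathbb Z_p[\zeta]$, with $\zeta$ a primitive $p$-th root of unity. This is a complete discrete valuation ring of characteristic zero, with uniformiser $1-\zeta$ and residue field $\mathbb F_p$.

**Proposition 2.1.** There is a functor $W$, from even algebras and equivariant $*$-homomorphisms to finitely generated free $\mathfrak o$-modules, with a natural isomorphism
$$W(A)/(1-\zeta)W(A)\cong\hat H^0(K_0(A)).$$

*Proof.* Fix a separable commutative C\*-algebra $P$ with $K_0(P)=\mathbb Z[1/p]/\mathbb Z$, $K_1(P)=0$ and trivial action. Put $A'=A\otimes P$, $M=K_0(A)$ and $M'=M[1/p]/M$. By the Künneth theorem, $K_0(A')=M'$ and $K_1(A')=0$. The long exact sequence of Tate cohomology gives natural isomorphisms
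$$\hat H^{-1}(M')\cong\hat H^0(M),\qquad \hat H^0(M')\cong\hat H^{-1}(M)=0.$$
The groups $E_i=K_i^G(A')=K_i((A\rtimes G)\otimes P)$ are $p$-power torsion, again by the Künneth theorem.

Let $G$ rotate the open unit disc $\mathbb D$ faithfully, and tensor $A'$ with
$$0\to C_0(\mathbb D)\to C(\overline{\mathbb D})\to C(S^1)\to0.$$
Equivariant Bott periodicity identifies the equivariant K-theory of the ideal with $E_*$. The inclusion then induces multiplication by $t=1-\chi$, where $\chi$ is a faithful character and $R(G)=\mathbb Z[\chi]/(\chi^p-1)$.

The circle consists of one free orbit of points and one free orbit of open arcs. The boundary map for this decomposition is $1-\sigma$ on $M'$, up to a unit. Hence $K_0^G(A'\otimes C(S^1))=M'^G$ and $K_1^G(A'\otimes C(S^1))=M'_G$. We obtain a natural exact sequence
$$E_0\xrightarrow{t}E_0\xrightarrow{r}M'^G\to E_1\xrightarrow{t}E_1\to M'_G\xrightarrow{\partial}E_0\xrightarrow{t}E_0,$$
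in which $r$ forgets the action.

Up to a universal sign, $r\partial=\nu$. Indeed, on forgetting the action, the class of $m\in M'$ becomes the sum of the classes $\sigma^jm$ placed on the $p$ arcs. The non-equivariant boundary map sends the $j$-th of these to $\sigma^jm$.

Since $\hat H^0(M')=0$, the map $r\partial$ is onto. So $r$ is onto and $t$ is injective on $E_1$. But $t^p\in pR(G)$, so $t$ is locally nilpotent on $E_1$. Thus $E_1=0$, and $\partial$ is an isomorphism onto $\ker t$.

Put $L=tE_0=\ker r$. Surjectivity of $r\partial$ gives $E_0=L+\ker t$. Therefore
$$tL=L,\qquad L\cap\ker t\cong\ker(r\partial)=\hat H^{-1}(M')\cong\hat H^0(M).$$
The element $1+\chi+\dots+\chi^{p-1}$ kills $L$, and $L$ is $p$-power torsion. So $L$ is an $\mathfrak o$-module, with $\zeta$ acting as $\chi$. Define
$$W(A)=\{(x_k)_{k\ge1}\in L^{\mathbb N}: tx_1=0,\ tx_{k+1}=x_k\}.$$
On this module $t$ is the shift $(x_1,x_2,\dots)\mapsto(0,x_1,\dots)$. Hence $W(A)$ is torsion-free and $\bigcap_kt^kW(A)=0$. Since $tL=L$, the first coordinate identifies $W(A)/tW(A)$ with the finite group $L\cap\ker t$. As $\mathfrak o$ is complete, $W(A)$ is finitely generated, and hence free. Every step is functorial. ∎

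## 3. The counterexamples

### 3.1. A lattice encoding the projective plane

Let $\Pi$ be the set of points of $\mathbb P^2(\mathbb F_p)$ and $\mathcal R$ the set of collinear three-element subsets of $\Pi$. For $a\in\Pi$ choose $v_a\in\mathbb Z^3$ whose reduction $\bar v_a$ spans $a$. Label each $r\in\mathcal R$ as $\{a,b,c\}$ and choose integers $\lambda_r,\mu_r$ with
$$v_c-\lambda_rv_a-\mu_rv_b=p\,y_r,\qquad y_r\in\mathbb Z^3.$$

Let $L'$ be the $\mathbb Z[G]$-module with generators $e_a$ ($a\in\Pi$) and $f_r$ ($r\in\mathcal R$), and relations
$$\sigma e_a=e_a,\qquad \nu f_r=e_c-\lambda_re_a-\mu_re_b.$$
The $e_a$ and the $\sigma^if_r$ with $0\le i\le p-2$ form a $\mathbb Z$-basis. The assignments $e_a\mapsto v_a$ and $f_r\mapsto y_r$ define an equivariant map $\phi$ from $L'$ to the trivial module $\mathbb Z^3$.

Put $L=\mathbb Z^3\oplus\mathrm{Map}(G,L')$. Here $G$ acts on the second summand by translation, so that summand is a free module. Embed $L'$ equivariantly in $L$ by
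$$x\mapsto\big(\phi(x),(g^{-1}x)_{g\in G}\big).$$
Evaluation at the identity of $G$ shows that $L'$ has a complement $L_*$ as an abelian group.

Order $X=\Pi\sqcup\mathcal R\sqcup\{*\}$ by letting $a<r$ when $a\in r$, with $*$ the largest element. Put $L_a=\mathbb Ze_a$ and $L_r=\bigoplus_{i=0}^{p-2}\mathbb Z\sigma^if_r$, so that $L=\bigoplus_{x\in X}L_x$ as a group. The subgroups $L_{\le x}=\bigoplus_{y\le x}L_y$ are submodules:
$$L_{\le a}=\mathbb Ze_a,\qquad L_{\le r}=\mathbb Ze_a\oplus\mathbb Ze_b\oplus\mathbb Z[G]f_r,\qquad L_{\le*}=L.$$
All have $\hat H^{-1}=0$. Their groups $\hat H^0$ are $\mathbb F_p$, $\mathbb F_p^2$ and $\mathbb F_p^3$ respectively, and $e_a$ has class $\bar v_a$ in $\hat H^0(L)$.

### 3.2. The dimension group

Let $H_x=\mathbb Q\oplus L_x$, where a nonzero element is positive if its rational coordinate is strictly positive. This group is directed and has Riesz interpolation. On $H=\bigoplus_xH_x$, declare $h\ge0$ if $h_x>0$ for every maximal element $x$ of the support of $h$.

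If $h,h'\ge0$, then $h+h'$ is strictly positive at every maximal element of the union of their supports. It follows that $H$ is an ordered group. It also follows that the order ideal generated by $h\ge0$ is the sum of the $H_y$ over the downward closure of the support of $h$. So there are finitely many order ideals, and they include the groups $H_{\le x}=\bigoplus_{y\le x}H_y$. The group $H$ is unperforated, and $u=(1,0)\in H_*$ is an order unit.

To check interpolation, let $h^i\le k^j$ for $i,j\in\{1,2\}$. We choose $c_x$ by downward induction on $x$. Let $I_x$ be the set of $i$ with $h^i_y=c_y$ for all $y>x$, and define $J_x$ likewise for the $k^j$. For $i\in I_x$ and $j\in J_x$, the positive element $k^j-h^i$ vanishes above $x$, so $h^i_x\le k^j_x$. Choose $c_x$ with $h^i_x\le c_x\le k^j_x$ for all $i\in I_x$ and $j\in J_x$. If $x$ is maximal in the support of $c-h^i$, then $i\in I_x$, so $(c-h^i)_x>0$. Thus $h^i\le c$, and similarly $c\le k^j$.

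By [EHS] there is a unital AF algebra $A$ with $(K_0(A),K_0(A)_+,[1])=(H,H_+,u)$. It has finitely many ideals.

Extend $\sigma$ to $H=\mathbb Q^X\oplus L$ by the identity on $\mathbb Q^X$. It preserves each $H_{\le x}$, so it does not change the maximal elements of a support. It also preserves all rational coordinates. Thus it is an order automorphism of order $p$ fixing $u$.

### 3.3. Proof of Theorem A

Suppose that $\alpha\in\mathrm{Aut}(A)$ satisfies $\alpha^p=\mathrm{id}$ and $\alpha_*=\sigma$. The ideal $A_x$ with $K_0(A_x)=H_{\le x}$ is $\alpha$-invariant and even. By Proposition 2.1, the modules $W(A_a)$, $W(A_r)$ and $W(A)$ have ranks $1$, $2$ and $3$.

Let $w_a\in W(A)\cong\mathfrak o^3$ be the image of a generator of $W(A_a)$. Its reduction is a nonzero multiple of $\bar v_a$. If $a,b,c$ are not collinear, then $\det(w_a,w_b,w_c)$ is a unit. If $r=\{a,b,c\}$ is collinear, the three vectors lie in the image of $W(A_r)$, so their determinant is zero.

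Thus $a\mapsto[w_a]$ embeds $\mathbb P^2(\mathbb F_p)$ in $\mathbb P^2(\mathbb Q_p(\zeta))$, preserving collinearity and non-collinearity. Von Staudt's classical argument shows that this is impossible. We may assume that the embedding fixes the frame
$$\xi=(1:0:0),\quad \eta=(0:1:0),\quad P_0=(0:0:1),\quad Q_1=(1:1:1).$$
Over any field, the points $Z=(1:1:0)$, $P_m=(m:0:1)$ and $Q_m=(m:1:1)$ are the following intersections of distinct lines:
$$Z=\xi\eta\cap P_0Q_1,\qquad Q_{m+1}=P_mZ\cap Q_1\xi,\qquad P_{m+1}=Q_{m+1}\eta\cap P_0\xi.$$
By induction the embedding sends $P_m$ to $P_m$ for all $m\ge0$. Since $P_p=P_0$ over $\mathbb F_p$, we get $p=0$ in $\mathbb Q_p(\zeta)$, a contradiction.

For general $n$, write $n=pm$ with $p$ prime. On $K_0(A^{\oplus m})$ put
$$\sigma'(h_1,\dots,h_m)=(\sigma h_m,h_1,\dots,h_{m-1}).$$
This has order $n$. If $\alpha$ lifted $\sigma'$ and $\alpha^n=\mathrm{id}$, then $\alpha^m$ would preserve the first summand. Its restriction would be a lift of $\sigma$ with trivial $p$-th power. ∎

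### 3.4. Proof of Theorem D

Let $\Delta=\langle a,b\rangle\cong(\mathbb Z/2)^2$ act on the lattice $M_1$ with basis $g_1,g_2,g_3,s_1,s_2$. It fixes $s_1,s_2$, and
$$\begin{aligned}
ag_1&=g_1,& ag_2&=s_1-2g_1-g_2,& ag_3&=s_2-g_3,\\
bg_1&=s_1-g_1,& bg_2&=2g_3-s_2-g_2,& bg_3&=g_3.
\end{aligned}$$
Direct substitution gives $a^2=b^2=1$ and $ab=ba$. The map $f:M_1\to\mathbb F_2$ with $f(g_i)=1$ and $f(s_j)=0$ is invariant. Put
$$M=\{(m,k)\in M_1\oplus\mathbb Z: f(m)\equiv k\pmod 2\}.$$
Let $\Delta$ act on the first coordinate, and let $\sigma(m,k)=(m,-k)$. This is an action of $\langle\sigma\rangle\times\Delta$ on $M\cong\mathbb Z^6$.

With respect to $\sigma$ we have $\hat H^{-1}(M)=0$ and $V:=\hat H^0(M)=\ker f/2M_1$. A basis of $V$ is $g_1+g_2,\ g_2+g_3,\ s_1,\ s_2$. The operators $a-1$, $b-1$ and $ab-1$ send the first two basis vectors to
$$(s_1,\,s_1+s_2),\qquad(s_1+s_2,\,s_2),\qquad(s_2,\,s_1),$$
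respectively. So $S=\mathbb F_2s_1\oplus\mathbb F_2s_2$ is fixed pointwise by $\Delta$, and $(h-1)V=S$ for every $h\ne1$ in $\Delta$.

Suppose that an action as in Theorem D exists. By Proposition 2.1, $\Delta$ acts on $W\cong\mathbb Z_2^4$ with $W/2W\cong V$. For a character $\chi$ of $\Delta$, let $W_\chi\subset W$ be the corresponding eigenmodule.

Fix $h\neq1$. The two eigenmodules of $h$ are direct summands of $W$ containing $(h\pm1)W$. So their reductions contain $S$. Their ranks add up to $4$, so each has rank $2$ and reduction $S$. On each of them, any $h'\in\Delta$ is congruent to $1$ modulo $2$, so the projections $(1\pm h')/2$ are defined. Each eigenmodule of $h$ is therefore $W_\chi\oplus W_{\chi'}$, where $\chi,\chi'$ are the two characters with the relevant value at $h$.

Any two distinct characters agree at some $h\ne1$. Hence the reductions of the four modules $W_\chi$ are pairwise complementary subspaces of $S$. They must be four distinct lines, but $\mathbb F_2^2$ has only three. ∎

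## 4. Tools from classification

From now on $G$ is any finite group. A *$G$-algebra* is a separable nuclear UCT C\*-algebra with a $G$-action. An abelian group is *rational* if it is a $\mathbb Q$-vector space. Rational $G$-modules are semisimple, and they are injective as $\mathbb Z[G]$-modules. We write $\mathcal Q$ for the universal UHF algebra. If $F$ is unital with a unique trace, we identify $T(X\otimes F)$ with $T(X)$.

We use the following results. The first three are Theorem A (in the form of Theorem 9.9), Corollary C and Theorem B of [CGSTW].

**(C1)** Every isomorphism between the invariants $KT$ of two classifiable algebras is induced by an isomorphism.

**(C2)** Let $X$ be unital, separable, nuclear and UCT, and let $Y$ be classifiable. Every morphism of Elliott invariants from $X$ to $Y$ that sends traces on $Y$ to faithful traces on $X$ is induced by a unital embedding.

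**(C3)** In the same setting, unital embeddings up to approximate unitary equivalence correspond bijectively to those morphisms of the total invariant $\underline KT_u$ that send traces to faithful traces. By Elliott intertwining, isomorphisms of total invariants of classifiable algebras are induced by isomorphisms.

**(R1)** [BS, Theorem 2.3] Let $X\cong X\otimes M_{|G|^\infty}$ be unital and separable. Every homomorphism from $G$ to $\mathrm{Aut}(X)$ modulo approximate unitary equivalence lifts to a Rokhlin action.

**(R2)** [I1, Theorem 3.5] Two pointwise approximately unitarily equivalent Rokhlin actions on a unital separable algebra are conjugate by an approximately inner automorphism.

**Lemma 4.1.** Let $D,D'$ be stably finite classifiable algebras with rational K-groups.

(a) Every $G$-action on $KT(D)$ is induced by a Rokhlin action.

(b) If $D,D'$ carry Rokhlin actions, every equivariant isomorphism $KT(D)\to KT(D')$ is induced by an equivariant isomorphism.

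*Proof.* By (C1), $D\cong D\otimes\mathcal Q$. Its K-theory with finite coefficients vanishes. So its total invariant consists of $KT(D)$ and the natural exact sequence
$$0\to\mathrm{Aff}\,T(D)/\overline{\rho_D(K_0(D))}\to\overline K_1^{\rm alg}(D)\to K_1(D)\to0.$$
The outer terms are rational, hence so is the middle one.

For (a), split the sequence and let $G$ act diagonally. Then apply (C3) and (R1). For (b), both sequences split equivariantly by semisimplicity. So the given isomorphism extends to an equivariant isomorphism of total invariants. Apply (C3) and (R2). ∎

Let $\mathcal K$ be the compact operators on $\ell^2(G)\otimes\ell^2(\mathbb N)$, with $G$ acting by conjugation with the regular representation. Write $X^s=X\otimes\mathcal K$, and extend traces to $X^s$ using $\mathrm{Tr}$. Direct sums of equivariant homomorphisms into $X^s$ are formed with invariant isometries.

Any $*$-homomorphism $\varphi:X\to Y$ between $G$-algebras, equivariant or not, gives an equivariant one:
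$$\hat\varphi:X^s\to Y\otimes B(\ell^2G)\otimes\mathcal K\cong Y^s,\qquad \hat\varphi(x\otimes k)=\sum_g g\varphi(g^{-1}x)\otimes e_{gg}\otimes k.$$

In Theorem B, (1)⇒(2)⇒(3) is clear. In the next two sections we assume (3) and prove (1).

## 5. An auxiliary algebra with enlarged K-theory

Write $\Gamma_i=K_i(A)$, $u=[1_A]$, $T=T(A)$ and $\rho=\rho_A$, with the given $G$-action. Fix an invariant trace $\tau_0\in T$. Let $\Bbbk\subset\mathbb R$ be the countable field generated by $\tau_0(\Gamma_0)$, and let $\Lambda\subset\mathrm{Aff}\,T$ be the $\Bbbk$-span of $\rho(\Gamma_0)$.

Let $J=\bigoplus_{\mathbb N}\mathbb Q[G]$. Every countable rational $G$-module containing $J$ is isomorphic to $J$.

By Lemma 4.1(a) and Elliott's range theorem [E2], there are the following classifiable algebras with Rokhlin actions.

- $D=A\otimes\mathcal Q$, with an action inducing $\sigma$ on $\Gamma_i\otimes\mathbb Q$ and on $T$.
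- $F$, with a unique trace, $K_0(F)=\Bbbk\oplus J$ and $K_1(F)=J$ as modules. The unit is $(1,0)$ and the pairing is the first coordinate.
- $U=\mathcal Q$.

Put $E=D\otimes F$. Then $T(E)=T$, and the Künneth theorem gives $\rho_E(K_0(E))=\Lambda$. Here products of two $K_1$-classes pair trivially with traces, since they are images of the Bott element of $C(\mathbb T^2)$. For $i=0,1$, the submodule $u\otimes J\subset K_i(E)$ meets the image of $K_i(D)$ trivially. For $i=0$ it lies in $\ker\rho_E$.

**Proposition 5.1.** There are a unital simple $G$-algebra $B$, an equivariant isomorphism $E\cong B\otimes U$, and equivariant injections $s_i:\Gamma_i\to K_i(B)$ such that:

- $K_i(B)=s_i(\Gamma_i)\oplus\Omega_i$ for a rational submodule $\Omega_i$;
- $s_0(u)=[1_B]$;
- the inclusion $D\otimes1\subset E\cong B\otimes U$ induces $s_i\otimes\mathrm{id}_{\mathbb Q}$.

*Proof.* **Step 1: replacing $N$.** The suspension $SN$ is quasidiagonal [V], so there is an embedding $\eta:SN\to\ell^\infty(\mathcal Q)/c_0(\mathcal Q)$. The map $x\mapsto(\eta(g^{-1}x))_g$ embeds $SN$ equivariantly in $\ell^\infty(\mathbb N\times G,\mathcal Q)/I$, where $I=c_0(\mathbb N\times G,\mathcal Q)$ and $G$ acts by translation. Taking the preimage gives an extension of $G$-algebras
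$$0\to I\to R_0\to SN\to0.$$
The coordinate maps $R_0\to C(G,\mathcal Q)$ show that $I\to R_0$ is injective on both $K_*$ and $K_*^G$. So the boundary maps vanish.

Put $R=SR_0$. By Bott periodicity there are equivariant surjections $K_i(R)\to K_i(N)=\Gamma_i$ with rational kernels. Moreover, some $\xi\in K_0^G(R)$ maps to $[1_N]\in K_0^G(N)$. Countably many point evaluations $R^+\to\mathcal Q$ separate the points of the unitisation $R^+$.

**Step 2: a unital building block.** Let $M$ be the unital simple AF algebra with $K_0(M)=\Bbbk\oplus\mathbb Zz$, strictly ordered by the first coordinate and with unit $(1,0)$. Let $F_0\subset M$ be a unital simple AF subalgebra corresponding to the summand $\Bbbk$. Give both the trivial action, and set
$$Y=M\otimes R+F_0\otimes1\subset M\otimes R^+.$$
This unital $G$-algebra has the following properties.

**(Y1)** There are equivariant surjections $\kappa_i:K_i(Y)\to\Gamma_i$ whose kernels are rational and contain $K_i(F_0)$.

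Indeed, $K_i(Y)=K_i(F_0)\oplus(\Bbbk\otimes K_i(R))\oplus(z\otimes K_i(R))$. Project to the last summand and use Step 1.

**(Y2)** All tracial states on $Y$ induce the same map $\theta:K_0(Y)\to\Bbbk$.

Indeed, $M\otimes R$ is a suspension. Extreme traces on its unitisation factor through point evaluations, which are null-homotopic on $M\otimes R$. So all tracial states vanish on $K_0(M\otimes R)$, and $F_0$ has a unique trace.

**(Y3)** There is a full invariant projection $P\in Y^s$ with $\kappa_0[P]=u$ and $d_1:=\theta[P]\in\mathbb N$.

Indeed, write the image of $z\otimes\xi$ in $K_0^G(Y)$ as $[P]-[1\otimes q]$, with $q\in\mathcal K$ an invariant projection. Adding a copy of $1_Y$ to both terms makes $P$ full.

**(Y4)** There are unital homomorphisms $\pi_k:Y\to F_0$, $k\ge1$, such that every tail of the sequence separates points.

Indeed, $M\otimes\mathcal Q$ embeds unitally in $F_0$ by (C2). Use the evaluations from Step 1, each repeated infinitely often.

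**Step 3: the inductive limit.** By (C2) there are unital embeddings $\iota:F_0\to F\subset E$ and $a_0:E\to F_0$, the latter inducing the trace $\tau_0$. Let $\lambda$ be an endomorphism of $F_0$ that scales the trace by $1/|G|$. Apply the construction $\varphi\mapsto\hat\varphi$ to $\lambda a_0:E\to Y$ and to $\iota\lambda\pi_k:Y\to E$. This gives equivariant homomorphisms
$$a:E^s\to Y^s,\qquad b_k:Y^s\to E^s.$$

The map $a$ is injective with image in $F_0\otimes\mathcal K$, so it sends nonzero elements to full elements. It induces $x\mapsto\tau_0(x)\in K_0(F_0)$ on $K_0$, and zero on $K_1$. On traces,
$$\omega\circ a=\tau_0\quad(\omega\in T(Y)),\qquad \tau\circ b_k=\omega_k\quad(\tau\in T),$$
where $\omega_k\in T(Y)$ does not depend on $\tau$.

Put $m_k=(k+1)^2-1$, and define equivariant endomorphisms of $E^s\oplus Y^s$ by
$$\varphi_k(x,y)=\big(x^{\oplus m_k}\oplus b_k(y),\ a(x)^{\oplus m_k}\oplus y\big).$$
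The limit of this system is simple. An element with nonzero first component becomes full at the next stage, and it stays full. By (Y4), every nonzero element eventually has nonzero first component.

Let $p_1=(1_E\otimes q,P)$, with $q$ as in (Y3), so that $q$ has rank $d_1$. Put $p_{k+1}=\varphi_k(p_k)$ and $B_k=p_k(E^s\oplus Y^s)p_k$. Then $B=\varinjlim B_k$ is a unital simple $G$-algebra.

Each $p_k$ is full, so $K_i(B_k)=K_i(E)\oplus K_i(Y)$. Since $\kappa_ia_*=0$, the maps $(x,y)\mapsto\kappa_i(y)$ are compatible with the connecting maps. They induce equivariant surjections $K_i(B)\to\Gamma_i$, with $[1_B]\mapsto u$. The kernel $\Omega_i$ is a limit of the rational groups $K_i(E)\oplus\ker\kappa_i$, so it is rational.

The submodule $u\otimes J\subset K_i(E)$ is killed by $a_*$ and multiplied by $m_k$ at each stage. Hence it embeds in $\Omega_i$. For $i=0$ its image lies in $\ker\rho_B$.

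**Step 4: traces.** Every tracial state of $E$ or $Y$ takes the same value $d_k$ on the corresponding component of $p_k$, where $d_{k+1}=(k+1)^2d_k$. Dividing by $d_k$ identifies $\mathrm{Aff}\,T(B_k)$ with $\mathrm{Aff}\,T\oplus\mathrm{Aff}\,T(Y)$. With $\varepsilon_k=(k+1)^{-2}$, the connecting map is
$$(f,h)\mapsto\big((1-\varepsilon_k)f+\varepsilon_kh(\omega_k),\ (1-\varepsilon_k)f(\tau_0)+\varepsilon_kh\big).$$

Let $(f_l,h_l)_{l\ge k}$ be the successive images of a pair of norm at most $1$. Then
$$\|f_{l+1}-f_l\|\le2\varepsilon_l,\qquad\|h_{l+1}\|\le\|f_l\|+\varepsilon_l.$$
By the first inequality $\lim f_l$ exists. This defines a unital equivariant linear map $\mathrm{Aff}\,T(B)\to\mathrm{Aff}\,T$, which is isometric by the second inequality. Its range is dense because $\sum_{l\ge k}\varepsilon_l\to0$. So it is an isomorphism of order unit spaces, and $T(B)=T$ equivariantly.

A $K_0$-class at any stage gives a pair $(f,c)$ with $f\in\Lambda$ and $c\in\Bbbk$ constant. One stage later this pair has the form $(f,f(\tau_0))$ with $f\in\Lambda$. Since $\prod_{l\ge k}(1-\varepsilon_l)=k/(k+1)$, a pair of this form at stage $k$ has limit
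$$f(\tau_0)+\tfrac{k}{k+1}\big(f-f(\tau_0)\big).$$
This formula defines a bijection of $\Lambda$. All pairs of this form come from classes $(x,a_*x)$, which map into $\Omega_0$. Hence
$$\rho_B(K_0(B))=\rho_B(\Omega_0)=\Lambda.$$

**Step 5: comparison with $E$.** The modules $\Omega_i$ are injective, so there are equivariant sections $s_i':\Gamma_i\to K_i(B)$. Put $s_1=s_1'$.

By semisimplicity, the map $\rho-\rho_Bs_0':\Gamma_0\otimes\mathbb Q\to\Lambda$ lifts equivariantly through $\rho_B$ to a map $\ell:\Gamma_0\otimes\mathbb Q\to\Omega_0$. As $\mathbb Qu$ is a trivial direct summand, we may arrange that $\ell(u)=[1_B]-s_0'(u)$. Then $s_0=s_0'+\ell$ is an equivariant section with $s_0(u)=[1_B]$ and $\rho_Bs_0=\rho$.

Both $K_0(E)$ and $K_0(B\otimes U)$ are countable rational modules containing $\Gamma_0\otimes\mathbb Q$. In both cases the pairing is a surjection onto $\Lambda$ extending $\rho$. In both cases its kernel contains a copy of $J$ that meets $\Gamma_0\otimes\mathbb Q$ trivially. Fix a module complement $\Lambda'$ of $\rho(\Gamma_0\otimes\mathbb Q)$ in $\Lambda$. By semisimplicity, both modules decompose as
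$$(\Gamma_0\otimes\mathbb Q)\oplus\Lambda'\oplus J,\qquad\text{with pairing }(x,f,j)\mapsto\rho(x)+f.$$
Likewise both $K_1$-groups decompose as $(\Gamma_1\otimes\mathbb Q)\oplus J$.

So there is an equivariant isomorphism $KT(E)\cong KT(B\otimes U)$ restricting to $s_i\otimes\mathrm{id}$ on $K_i(D)$. Both algebras are classifiable and carry Rokhlin actions. Lemma 4.1(b) completes the proof. ∎

## 6. Cancelling the surplus

Identify $E=D\otimes F=B\otimes U$, and regard $D$ and $B$ as invariant subalgebras of $E$. Restriction identifies each of $T(D)$ and $T(B)$ with $T(E)=T$. Define the unital $G$-algebra
$$C=\{f\in C([0,1],E): f(0)\in D,\ f(1)\in B\}.$$
Up to sign, the boundary maps of $0\to SE\to C\to D\oplus B\to0$ are
$$(\Gamma_i\otimes\mathbb Q)\oplus(\Gamma_i\oplus\Omega_i)\to(\Gamma_i\otimes\mathbb Q)\oplus\Omega_i,\qquad(x,y,w)\mapsto(y\otimes1-x,\ w).$$
They are onto, with kernel $\Gamma_i$. Hence, equivariantly,
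$$(K_0(C),[1],K_1(C))=(\Gamma_0,u,\Gamma_1),\tag{6.1}$$
and $\mathrm{ev}_0:C\to D$ induces $y\mapsto y\otimes1$.

The algebra $C$ is not simple and has too many traces. We correct both defects using a homotopy that need not be equivariant.

**Lemma 6.1.** There are equivariant continuous affine maps $\pi:T(C)\to T$ and $e:T\to T(C)$, a classifiable algebra $F'$ with a unique trace, and a point-norm continuous path of unital homomorphisms $\Phi_r:C\to C\otimes F'$, $r\in[0,1]$, such that:

(a) $\rho_C(y)(\omega)=\rho(y)(\pi\omega)$ for $y\in\Gamma_0$ and $\omega\in T(C)$;

(b) $\Phi_0(c)=c\otimes1$, and $\Phi_1$ sends nonzero elements to full elements;

(c) the induced maps $\Phi_r^*:T(C)\to T(C)$ satisfy $\pi\Phi_r^*=\pi$ and $\Phi_1^*=e\pi$.

*Proof.* There is a point-norm continuous path of automorphisms of $U\otimes U$ from the identity to the flip. To get one, join the flip unitary of each matrix factor to $1$ and take the infinite tensor product of the resulting inner automorphisms. Tensoring with $\mathrm{id}_B$ gives a path $\gamma_t$ of automorphisms of $E\otimes U=B\otimes U\otimes U$ that preserve every trace.

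We identify $C\otimes U$ with the algebra of functions $[0,1]\to E\otimes U$ that start in $D\otimes U$ and end in $B\otimes1\otimes U$. So there is a unital homomorphism
$$\psi:D\to C\otimes U,\qquad\psi(d)(t)=\gamma_t(d\otimes1).$$
Put $\pi=\psi^*$ and $e(\tau)=\int_0^1\tau\circ\mathrm{ev}_t\,dt$. Clearly $e$ is equivariant.

The central subalgebra $C[0,1]$ shows that every extreme trace of $C$ has the form $\tau\circ\mathrm{ev}_t$ with $\tau\in T$. We have $\pi(\tau\circ\mathrm{ev}_t)=\tau$, so $\pi$ is equivariant. Since $\mathrm{ev}_t$ and $\mathrm{ev}_0$ are homotopic as maps into $E$, (a) holds on extreme traces, and hence everywhere.

We build the path in two stages. First, for $v,w\in[0,1]$ with $\max(v,w)=1$, put
$$\Theta_{v,w}(f)(t)=\gamma_{vt}\big(f(wt)\otimes1\big).$$
At $t=0$ this lies in $D\otimes U$. At $t=1$ it lies in $B\otimes1\otimes U$, because either $v=1$ or $f(w)\in B$. So $\Theta_{v,w}$ maps $C$ into $C\otimes U$.

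Moving from $(0,1)$ through $(1,1)$ to $(1,0)$ gives a path from $\mathrm{id}\otimes1$ to $\psi\circ\mathrm{ev}_0$. The induced maps on traces send $\tau\circ\mathrm{ev}_t$ to $\tau\circ\mathrm{ev}_{wt}$, so they preserve $\pi$.

Second, embed $C[0,1]$ unitally in $\mathcal Q$ so that the trace restricts to Lebesgue measure. For $w\in[0,1]$ define
$$j_w:C\to C([0,1],E)\subset D\otimes F\otimes\mathcal Q,\qquad j_w(f)(t)=f(wt).$$
Put $F'=U\otimes F\otimes\mathcal Q$. The maps $(\psi\otimes\mathrm{id})j_w:C\to C\otimes F'$ form a path starting at $(\psi\circ\mathrm{ev}_0)\otimes1$. On traces they induce
$$\omega\mapsto\int_0^1\pi(\omega)\circ\mathrm{ev}_{wt}\,dt.$$
These maps preserve $\pi$, and for $w=1$ we get $e\pi$. The map $j_1$ is a unital embedding into a simple algebra, so $(\psi\otimes\mathrm{id})j_1$ sends nonzero elements to full elements.

Tensor the first path with $1_{F\otimes\mathcal Q}$ and concatenate it with the second. ∎

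Reparametrise so that $\Phi_r=\Phi_1$ for $r\ge\frac12$. Let $\mathcal I$ be the unitisation of $C_0((0,1]\times G)\otimes F'$, where $G$ acts only by translation on the coordinate $G$. Let $\mathcal Z'=\mathcal Z^{\otimes G}\otimes\mathcal Z\cong\mathcal Z$, where $G$ permutes the factors of $\mathcal Z^{\otimes G}$.

**Lemma 6.2.** There is a unital equivariant embedding $\mathcal I\to\mathcal Z'$.

*Proof.* The unitisation of $C_0(0,1]\otimes F'$ has the K-theory of $\mathbb C$ and a faithful trace. So it embeds in $\mathcal Z$ by (C2).

Choose orthogonal positive elements $x,y\in\mathcal Z$ of norm one. Let $h\in\mathcal Z^{\otimes G}$ have $x$ in the factor indexed by the identity and $y$ in all other factors. The translates of $h$ are mutually orthogonal. Its spectrum is $[0,1]$, because $\mathcal Z$ has no nontrivial projections.

The multiplication map $(0,1]^2\to(0,1]$ gives an embedding
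$$C_0(0,1]\otimes F'\to C_0(0,1]\otimes\big(C_0(0,1]\otimes F'\big)\to C^*(h)\otimes\mathcal Z\subset\mathcal Z'.$$
Its translates have orthogonal ranges. Take their sum and unitise. ∎

**Proof of Theorem B.** Define $\Phi:C\to C\otimes\mathcal I\subset C\otimes\mathcal Z'$ by
$$\Phi(c)(r,g)=(g\otimes\mathrm{id}_{F'})\,\Phi_r(g^{-1}c).$$
At $r=0$ the value is $c\otimes1$ for every $g$. So $\Phi$ is a well-defined unital homomorphism, and it is equivariant by construction. Let
$$A'=\varinjlim\big(C\otimes\mathcal Z'^{\otimes k},\ \Phi\otimes\mathrm{id}\big).$$
This is a unital $G$-algebra.

*K-theory.* Shrinking the variable $r$ to $0$ gives a homotopy from $\Phi$ to $c\mapsto c\otimes1$. So $C\to A'$ induces an isomorphism on K-theory, and (6.1) holds for $A'$.

*Simplicity.* Let $0\ne c\in C$. Choose a nonzero scalar function $k\in\mathcal I$ supported in $[\frac12,1]\times\{1_G\}$. Then $\Phi(c)(1\otimes k)$ is the function $k\,\Phi_1(c)$. Since $\Phi_1(c)$ is full, the ideal generated by $\Phi(c)$ contains $1\otimes k$. This element is full in $C\otimes\mathcal Z'$.

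Since $\mathcal Z'^{\otimes l}$ is unital, simple and nuclear, every nonzero ideal of $C\otimes\mathcal Z'^{\otimes l}$ contains some $c\otimes1\ne0$. Hence $A'$ is simple.

*Traces.* We have $T(A')=\varprojlim(T(C),\Phi^*)$. The trace of $\mathcal Z'$ restricts on $\mathcal I$ to the integral of the trace of $F'$ against a probability measure $\mu$ on $[0,1]\times G$. Faithfulness gives $\delta:=\mu([\frac12,1]\times G)>0$. Also
$$\Phi^*\omega=\int g\,\Phi_r^*(g^{-1}\omega)\,d\mu(r,g).$$

Lemma 6.1(c) and the equivariance of $\pi$ give $\pi\Phi^*=\pi$. Since $e$ is also equivariant, the integrand equals $e\pi(\omega)$ for $r\ge\frac12$. Therefore
$$\pi\omega=\pi\omega'\quad\Longrightarrow\quad\|\Phi^*\omega-\Phi^*\omega'\|\le(1-\delta)\|\omega-\omega'\|.$$

Thus $\pi$ induces an equivariant continuous affine map $T(A')\to T$. Each fibre is an inverse limit of nonempty compact sets, so it is nonempty. If $(\omega_k)$ and $(\omega_k')$ lie in the same fibre, then $\|\omega_k-\omega_k'\|\le2(1-\delta)^l$ for all $l$. So the map is an affine homeomorphism. By Lemma 6.1(a) it respects the pairing.

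It follows that $A'\otimes\mathcal Z$, with the trivial action on the last factor, is classifiable and has invariant equivariantly isomorphic to $(KT(A),\sigma)$. By (C1) this isomorphism is induced by an isomorphism $A'\otimes\mathcal Z\cong A$. Transporting the action to $A$ gives the required lift. ∎

## 7. Proof of Corollary C

A classifiable algebra is purely infinite or stably finite. The first case is Katsura's theorem. In the second case, Katsura's theorem for $A\otimes\mathcal O_\infty$ verifies condition (2) of Theorem B.

Now let $A$ be a simple AF algebra. If $K_0(A)=\mathbb Z$, the action is trivial, so assume otherwise. If $A$ is unital, it is classifiable and its traces are the states of $K_0(A)$. So the first part applies.

Suppose that $A$ is nonunital, with scale $\Sigma$. Choose an invariant order unit $u$. Let $A_u$ be the unital AF algebra with invariant $(K_0(A),K_0(A)_+,u)$, equipped with a lifted action. Its pairing $\rho$ has dense range, and a nonzero class $x$ is positive exactly when $\rho(x)$ is strictly positive [EHS].

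Put $\nu=\sum_g\sigma_g$. For $x\ge0$, the construction $\varphi\mapsto\hat\varphi$ shows that $\nu x$ is the class of an invariant projection in $A_u^s$.

We claim that if $y,z\in\Sigma$ and $z$ is invariant, then there is $x\ge0$ with $y\le z+\nu x\in\Sigma$. The set $\Sigma$ is invariant, hereditary and upward directed, and it has no maximal element. So there are $y_1,y_2,y_3\in\Sigma$ with
$$z,\ \sigma_gy\le y_1<y_2,\qquad\sigma_gy_2\le y_3\qquad(g\in G).$$
The invariant functions $f_j=\rho(\nu y_j)/|G|$ satisfy
$$\rho(y),\ \rho(z)\le f_1<f_2\le\rho(y_3).$$
Choose $x$ with $\rho(x)$ so close to $\big(\tfrac12(f_1+f_2)-\rho(z)\big)/|G|$ that $\rho(x)>0$ and $f_1<\rho(z+\nu x)<f_2$. Then $y\le z+\nu x\le y_3$, which proves the claim.

Iterating the claim from $z=0$ gives elements $x_k\ge0$ such that the partial sums of $\sum_k\nu x_k$ are cofinal in $\Sigma$. Represent the classes $\nu x_k$ by mutually orthogonal invariant projections in $A_u^s$. The hereditary subalgebra they generate is invariant and AF, and it has scale $\Sigma$. By Elliott's theorem [E1], it is isomorphic to $A$ by an isomorphism inducing the identity on $K_0$. Transport the action to $A$. ∎
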